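\documentclass[12pt]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{cor}{Corollary}

\begin{document}

\title{Symplectic 4-manifolds, sphere bundles and torus bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed symplectic 4-manifold with canonical class $K$.
If $K$ is a torsion class and $\pi_1(M)$ embeds in some $GL(n,\mathbb{C})$
then $M$ is homeomorphic to the $K3$ surface, the Enriques surface
or a torus bundle over the torus.
The proof rests on the inequality $\beta_1(M;\mathbb{F}_2)\leq4$,
which we prove whenever $K=0$, for any fundamental group.
If $\pi_2(M)\cong{Z}$ and $\pi_1(M)\not=1$ then $M$ is diffeomorphic to
an $S^2$-bundle space, and so is geometric, except perhaps when
$\chi(M)=0$ and $K$ is a nonzero multiple of the spherical class.
\end{abstract}

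\maketitle

Hillman has shown that a closed 4-manifold with $\pi_2\cong{Z}$ and
$\pi_1\not=1$ has the homotopy type of an orbifold bundle space
over a 2-orbifold, and that apart from one family these spaces have geometry
$\mathbb{S}^2\times\mathbb{E}^2$ or $\mathbb{S}^2\times\mathbb{H}^2$ \cite{Hi10}.
This is part of a programme for recognizing geometric 4-manifolds
from their algebraic topology \cite{Hi02}.
The theorems of that programme say little about smooth structures,
and they need strong hypotheses on the fundamental group, such as solvability.
In this paper we address both limitations for two classes of
symplectic manifolds which are expected to be geometric.
The two classes meet at the homotopy type of $S^2\times{T^2}$.

The first class consists of the closed symplectic 4-manifolds
whose canonical class $K$ is torsion.
The known examples are the $K3$ surface, the Enriques surface
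and the orientable torus bundles over the torus,
and it is conjectured that there are no others (see \cite{Li06,FV13}).
The torus bundles all have solvable geometries \cite{Ue90}.
Morgan and Szab\'o determined the homeomorphism type
in the simply-connected case \cite{MS97},
and Bauer and Li determined the possible rational Betti numbers
in general \cite{Ba08,Li06}.
Friedl and Vidussi showed that if $\pi=\pi_1(M)$ is infinite
and residually finite and $H^2(\pi;\mathbb{Z}[\pi])=0$ then $M$ is aspherical,
and that in favourable cases $\pi$ determines $M$ up to homeomorphism \cite{FV13}.
These results do not show that $\pi$ is solvable,
nor do they exclude $\pi\cong{Z^2}$,
when $M$ would be an exotic $\mathbb{S}^2\times\mathbb{E}^2$-manifold.
Our main result is Theorem 4, in \S4,
which proves the conjecture up to homeomorphism whenever
$\pi$ is a linear group in characteristic $0$.

In \S1 we state the results of gauge theory that we shall use.
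In \S2 we show that when $\chi=\sigma=0$ and $2\leq\beta_1\leq4$
the Seiberg-Witten invariant of a spin structure is given,
modulo $(2)$, by the spin bordism class of the fibre of the Albanese map.
The use of $Pin(2)$-symmetry here goes back to \cite{MS97},
and the case $\beta_1=4$ is essentially due to Ruberman and Strle \cite{RS00}.
Baraglia has expressed the {\it mod}-(2) invariants of all spin structures
in terms of the index bundle \cite{Bar23},
and our Lemma 1 is a special case of that work, with a direct proof.
The point of our formula is that it is a polynomial of low degree
in the spin structure.
In \S3 we deduce that $\beta_1(M;\mathbb{F}_2)\leq4$ whenever $K=0$.
This extends the Bauer-Li inequality from rational to {\it mod}-(2) coefficients,
and lets us apply the Lubotzky alternative,
as Friedl and Vidussi did for manifolds with a free circle action \cite{FV11}.

The second class consists of the symplectic manifolds with $\pi_2\cong{Z}$
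and $\pi_1\not=1$.
If $\chi<0$ these are diffeomorphic to $S^2$-bundle spaces,
by a theorem of Liu \cite{Liu96}.
What remains is the question of exotic symplectic $S^2$-bundles over the torus.
In \S5 we compare the counts of pseudoholomorphic tori in the finite
covering spaces of such a manifold,
using a calculation of Ionel and Parker \cite{IP97}.
In \S6 we show that the resulting relations have no nontrivial solution.
We conclude in \S7 that the manifold is standard unless $K$ is a nonzero
multiple of the class of the fibre.
We have not been able to exclude this last case,
or to remove the linearity hypothesis from Theorem 4.

\section{some standard results}

All 4-manifolds shall be closed, connected, oriented and smooth,
and we identify $H^2$ with $H_2$ by Poincar\'e duality.
Let $(M,\omega)$ be symplectic. Then $K^2=2\chi(M)+3\sigma(M)$.
For $E\in{H^2(M;\mathbb{Z})}$ let $SW(E)$ be the Seiberg-Witten invariant
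of the $Spin^c$-structure obtained by twisting the canonical one by $E$.
We shall only need classes with $E^2=K\cdot{E}$,
for which the moduli space has dimension 0.
If $b^+=1$ we use the chamber determined by $\omega$,
and write $SW^-(E)$ for the invariant in the other chamber.
Signs are fixed by the homology orientation determined by $\omega$.

\begin{enumerate}
\item[(A)] $SW(0)=1$.
If $E\not=0$ and $SW(E)\not=0$ then $\omega\cdot{E}>0$ \cite{Ta94,Ta95}.

\item[(B)] If $K=0$ then $b^+\leq3$ \cite{Ba08,Li06}.
It follows from Rokhlin's Theorem that either $\sigma=-16$ and $\beta_1=0$,
or $\chi=\sigma=0$ and $\beta_1=b^++1$ is 2, 3 or 4.

\item[(C)] If $M$ is minimal and $K^2<0$ or $K\cdot\omega<0$ then $M$ is
diffeomorphic to $CP^2$ or to the total space of an $S^2$-bundle
over an orientable surface \cite{Liu96}.

\item[(D)] If $b^+=1$ and $H^1(M;\mathbb{Z})$ has basis $\{a_1,a_2\}$ then
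\[SW(E)-SW^-(E)=\tfrac{\varepsilon}2(2E-K)\cdot(a_1\cup{a_2}),\]
where $\varepsilon=\pm1$ does not depend on $E$ \cite{LL95}.
Moreover $SW^-(E)=\pm{SW(K-E)}$.

\item[(E)] If $M$ is minimal then $SW(E)$ is Taubes' count $Gr(E)$
of embedded pseudoholomorphic curves in the class $E$ \cite{Ta99,LL01}.
\end{enumerate}

\section{spin structures and the albanese fibre}

In this section $M$ need not be symplectic.
We assume that it has a spin structure $s$, that $\chi(M)=\sigma(M)=0$,
and that $b=\beta_1(M)$ is 2, 3 or 4. Thus $b^+=b-1$.
Let $SW(M,s)$ be the invariant of the $Spin^c$-structure induced by $s$
(in either chamber, if $b^+=1$).

Let $A:M\to{T^b}$ be a smooth map which induces an isomorphism
on $H^1(-;\mathbb{Z})$.
The preimage $\Sigma$ of a regular value has framed normal bundle,
and so inherits a spin structure from $s$. Let
\[\alpha(M,s)=[\Sigma,s|_\Sigma]\in
\Omega_{4-b}^{Spin}\otimes\mathbb{F}_2\cong\mathbb{F}_2.\]
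Thus $\alpha$ is the Arf invariant of a surface if $b=2$,
the number of nonbounding circles if $b=3$, and the degree of $A$ if $b=4$.

Let $\mathcal{J}=H^1(M;\mathbb{R})/H^1(M;\mathbb{Z})$ be the Jacobian torus.
A {\it Quaternionic bundle} over $\mathcal{J}$ is a complex vector bundle
with an antilinear map $j$ which covers $-1$ and satisfies $j^2=-1$.
Let $KQ(\mathcal{J})$ be the Grothendieck group of such bundles.
The Dirac operators twisted by flat connections have an index
$ind(M,s)\in{KQ(\mathcal{J})}$, of rank $-\sigma(M)/8=0$.

Let $V$ and $W$ be Quaternionic bundles of the same rank,
and let $D:V\to{W}$ be a generic homomorphism commuting with $j$.
At the fixed points of $-1$ the map $D$ is quaternion-linear,
and we may assume that it is invertible there.
Elsewhere the involution is free and ordinary transversality applies.
Since the matrices of corank at least 2 have real codimension 8, the set
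\[\mathcal{Z}=\{a\in\mathcal{J}\mid\mathrm{Ker}(D_a)\not=0\}\]
is a closed submanifold of dimension $b-2$ on which $-1$ acts freely,
and the kernels form a line bundle $L$ over $\mathcal{Z}$.
Let $x\in{H^1(\mathcal{Z}/\pm1;\mathbb{F}_2)}$ be the class
of the double cover, and let
\[\delta=x^{b-2}[\mathcal{Z}/\pm1]\in\mathbb{F}_2.\]
If $q:\mathcal{Z}\to{S^{b-2}}$ is any map with $q(-a)=-q(a)$ then
$\delta$ is the {\it mod}-(2) degree of $q$,
as we see by passing to the induced map from $\mathcal{Z}/\pm1$ to $RP^{b-2}$.

We may also view $\mathcal{Z}$ as the zero set of a transverse equivariant
section of $Hom(\mathcal{O}(-1),W)$ over the projective bundle $P(V)$.
Since $j$ acts freely on $P(V)$ this bundle descends to $P(V)/j$,
and $\delta$ is the value on $[P(V)/j]$ of the product of its top
Stiefel-Whitney class with $x^{b-2}$.
Thus $\delta$ does not depend on $D$.
Replacing $D$ by $D\oplus1$ does not change $\mathcal{Z}$,
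and so $\delta=\delta(V-W)$ is a function on the elements of rank 0
in $KQ(\mathcal{J})$.

\begin{lemma}
$SW(M,s)\equiv\delta(ind(M,s))$ mod $(2)$.
\end{lemma}

\begin{proof}
We use finite-dimensional approximation of the monopole map \cite{BF04},
with its $Pin(2)$-symmetry (see \cite{Ba08,Li06,Bar23}).
This gives Quaternionic bundles $V$ and $W$ with $V-W=ind(M,s)$,
and a $Pin(2)$-equivariant map $f$ over $\mathcal{J}$
between the fibrewise one-point compactifications of
\[V\oplus\mathbb{R}^k\quad\text{and}\quad
W\oplus\mathbb{R}^k\oplus\mathbb{R}^{b-1}.\]
Here $S^1$ acts by scalar multiplication on $V$ and $W$,
and $j$ acts as $-1$ on the real summands.
On the fixed set of $S^1$ the map $f$ is the standard inclusion.
If $\eta\in\mathbb{R}^{b-1}$ is nonzero then $SW(M,s)$ is the signed number
of $S^1$-orbits in the preimage of the section $(0,0,\eta)$,
once $f$ has been made transverse to it.
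(When $b=2$ the sign of $\eta$ determines the chamber.)
This number is unchanged by equivariant homotopies of $f$
relative to the fixed set.

Choose $D:V\to{W}$ as above, and choose a map $q:P(V)\to\mathbb{R}^{b-1}$
with $qj=-q$ which has no zero on $\mathcal{Z}$.
This is possible since $\dim\mathcal{Z}<b-1$.
The map
\[g(a,v,y)=(D_av,\,y,\,|v|^2q([v]))\]
is equivariant, agrees with $f$ where $v=0$,
and vanishes only on the zero section $\mathcal{J}\times\{0\}$.
By linear interpolation we may assume that $f=g$ near the zero section.
The other zeroes of $f$ form a compact set on which $v\not=0$,
and $Pin(2)$ acts freely there.
After an equivariant perturbation we may assume that they are transverse.
They then form a 1-manifold, and so a finite union of $Pin(2)$-orbits.
Each of these consists of two $S^1$-orbits,
and so for small $\eta$ they contribute an even number to the count.

Near the zero section the equation $f=(0,0,\eta)$ says that $y=0$,
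$[v]\in\mathcal{Z}$ and $|v|^2q([v])=\eta$.
If $\eta$ is small and generic there is one transverse $S^1$-orbit
of solutions for each point of $\mathcal{Z}$ at which $q/|q|=\eta/|\eta|$.
The number of such points is congruent to $\delta$.
\end{proof}

\begin{theorem}
Let $M$ be a $4$-manifold with a spin structure $s$,
and such that $\chi(M)=\sigma(M)=0$ and $2\leq\beta_1(M)\leq4$.
Then $SW(M,s)\equiv\alpha(M,s)$ mod $(2)$.
\end{theorem}

\begin{proof}
Suppose first that $b=4$.
The bundle $L$ is Quaternionic.
Let $\mathbb{H}$ be the trivial Quaternionic bundle of complex rank 2.
Then $Hom(L,\mathbb{H})$ descends to a real bundle of rank 4 over the surface
$\mathcal{Z}/\pm1$, and so has an equivariant section with no zeroes.
This gives a map from $\mathcal{Z}$ to $P(\mathbb{H})=S^2$ which carries
$-1$ to the antipodal map and pulls back the tautological bundle to $L$.
Hence $\delta\equiv{c_1(L)[\mathcal{Z}]}$.
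On integrating over the fibres of $P(V)$ we see that
$c_1(L^*)[\mathcal{Z}]=c_2(W-V)[\mathcal{J}]$.
By the index theorem for families \cite{AS71}, $ch_1(ind(M,s))=0$ and
\[ch_2(ind(M,s))[\mathcal{J}]=\pm(a_1\cup{a_2}\cup{a_3}\cup{a_4})[M],\]
where the $a_i$ are a basis for $H^1(M;\mathbb{Z})$.
Thus $\delta\equiv\deg(A)$, and the result follows from Lemma 1.

Now suppose that $b=2$ or 3.
The degeneracy loci of two generic homomorphisms are then disjoint,
since they have codimension 2.
Therefore $\delta$ is additive.
For any spin 4-manifold with a map to $T^b$ we may pull back the
flat line bundles on $T^b$, and obtain a family of Dirac operators
parametrized by $\mathcal{J}$.
By the Real form of the index theorem for families \cite{AS71}
its index is a direct image in $K$-theory,
and so depends only on the bordism class in $\Omega_4^{Spin}(T^b)$.
Thus $\delta\circ{ind}$ and $\alpha$ are both homomorphisms to $\mathbb{F}_2$
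on the subgroup $B_b<\Omega_4^{Spin}(T^b)$ of classes with signature 0.

The torus is stably a wedge of spheres, and $\Omega_3^{Spin}=0$.
Hence $\alpha$ is an isomorphism on $B_2$,
while its kernel on $B_3$ is generated by the images of $B_2$
under the inclusions of the three coordinate subtori.
For a class in such an image the index is pulled back
along a projection of $\mathcal{J}$ onto a 2-torus.
We may then choose $D$ so that $\mathcal{Z}$ is the preimage of a finite set
on which $-1$ acts freely.
In this case $x=0$, and so $\delta=0$.
Thus for $b=2$ and for $b=3$ the homomorphism $\delta\circ{ind}$
is either $\alpha$ or 0.

It is not 0.
Let $Y$ be the result of 0-framed surgery on the trefoil knot if $b=2$,
and the circle bundle over $T^2$ with Euler number 1 if $b=3$.
Then $Y$ fibres over $S^1$ with fibre $T^2$,
and $S^1\times{Y}$ is symplectic, with $K=0$ and $\beta_1=b$.
Its canonical $Spin^c$-structure is induced by a spin structure,
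for which $\delta=1$, by (A) and Lemma 1.
\end{proof}

\section{homology with coefficients $\mathbb{F}_2$}

We now let the spin structure vary.

\begin{theorem}
Let $M$ be a symplectic $4$-manifold with $K=0$ and $\beta_1(M)>0$.
Then $\beta_1(M;\mathbb{F}_2)\leq4$.
\end{theorem}

\begin{proof}
Let $b=\beta_1(M)$. Then Theorem 2 applies to $M$, by (B).
Since $K=0$ the structure group of the tangent bundle reduces to $SU(2)$,
and so the canonical $Spin^c$-structure is induced by a spin structure $s$.
The spin structures on $M$ are the $s+y$ with $y\in{H^1(M;\mathbb{F}_2)}$,
and $s+y$ induces the canonical $Spin^c$-structure twisted by the
integral Bockstein $\beta(y)\in{H^2(M;\mathbb{Z})}$.
This is a torsion class, so $\omega\cdot\beta(y)=0$.
By (A) and Theorem 2 the function
\[\phi(y)=\alpha(M,s+y)\]
is 1 on the subspace $\mathrm{Ker}(\beta)$ and 0 elsewhere.
This subspace is the reduction of $H^1(M;\mathbb{Z})$, and has dimension $b$.
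Let $r$ be its codimension.
The restriction of $\phi$ to a complementary subspace is
$\Pi_{i\leq{r}}(1+y_i)$, in terms of linear coordinates $y_i$.
Hence $\phi$ is not given by any polynomial of degree less than $r$.

On the other hand, $\phi$ is a polynomial of degree at most $4-b$.
If $b=4$ it is constant.
If $b=3$ then $\Sigma$ is a union of circles,
and $\phi(y)=\phi(0)+y[\Sigma]$.
If $b=2$ then $s|_\Sigma$ corresponds to a quadratic refinement $Q$
of the intersection form on $H_1(\Sigma;\mathbb{F}_2)$ \cite{Jo80}.
Adding $y$ to the spin structure changes the Arf invariant by the value of $Q$
on the dual of $y|_\Sigma$, which is quadratic in $y$.
Therefore $r\leq4-b$, and so $\beta_1(M;\mathbb{F}_2)=b+r\leq4$.
\end{proof}

The bound is attained for each value of $b$.
For instance, the product of $S^1$ with the mapping torus of $-1$ on $T^2$
has $b=r=2$.

The {\it Lubotzky alternative} asserts that a finitely generated linear group
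which is not virtually solvable has subgroups $\Gamma$ of finite index with
$\beta_1(\Gamma;\mathbb{F}_p)$ arbitrarily large, for each prime $p$.
(See Window 9 of \cite{LS03}.)
A torsion class in $H^2(M;\mathbb{Z})$ pulls back to 0
in some finite covering space.

\begin{cor}[A]
Let $M$ be a symplectic $4$-manifold with $K$ torsion and $\sigma(M)=0$.
Then every finite-dimensional linear representation of $\pi_1(M)$
has virtually solvable image.
\end{cor}

\begin{proof}
We may assume that $K=0$, after passing to a finite cover.
Every finite cover of $M$ then has $K=0$ and $\beta_1>0$, by (B).
Thus $\beta_1(\Gamma;\mathbb{F}_2)\leq4$ for every subgroup $\Gamma$
of finite index in $\pi_1(M)$, and so also for every subgroup
of finite index in any quotient of $\pi_1(M)$.
The Lubotzky alternative now applies.
\end{proof}

\begin{cor}[B]
If $M$ is symplectic and $K$ is torsion then $\pi_1(M)$ is not virtually $Z^2$.
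\end{cor}

\begin{proof}
Otherwise we may assume that $\pi_1(M)\cong{Z^2}$ and $K=0$.
Then $\chi(M)=0$, by (B), and so $M$ is homeomorphic to the total space of
an $S^2$-bundle over $T^2$. (See Theorem 6.11 of \cite{Hi02}.)
The map $A$ is homotopic to the bundle projection.
By topological transversality (\S9.5 of \cite{FQ90})
$\Sigma$ is spin bordant to $S^2$, for each spin structure $s$ on $M$.
Hence $\alpha(M,s)=0$ for all $s$, which contradicts (A) and Theorem 2.
\end{proof}

\section{the main result}

We shall use the following theorem from \cite{Hi91}.
Let $M$ be a closed 4-manifold with $\chi(M)=0$ whose fundamental group $\pi$
is elementary amenable and virtually torsion-free.
Then either $\pi$ has two ends,
or $\pi$ is virtually an extension of $Z$ by a subgroup of $\mathbb{Q}$,
or $M$ is aspherical and $\pi$ is virtually polycyclic of Hirsch length 4.

\begin{theorem}
Let $M$ be a closed symplectic $4$-manifold whose canonical class is torsion,
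and suppose that $\pi=\pi_1(M)$ embeds in $GL(n,\mathbb{C})$ for some $n$.
Then $M$ is homeomorphic to one of
\begin{enumerate}
\item{the} $K3$ surface;
\item{the} Enriques surface;
\item{the} total space of a $T^2$-bundle over $T^2$.
\end{enumerate}
In particular, if $\pi$ is infinite then $M$ is homeomorphic to a manifold
with geometry $\mathbb{E}^4$, $\mathbb{N}il^3\times\mathbb{E}^1$,
$\mathbb{N}il^4$ or $\mathbb{S}ol^3\times\mathbb{E}^1$.
\end{theorem}

\begin{proof}
Since $\pi$ is finitely generated and linear over $\mathbb{C}$,
it is residually finite and virtually torsion-free.

The case $\sigma(M)\not=0$ is known, but we include it for completeness.
Every finite cover of $M$ has a further finite cover with $K=0$,
and this has signature $-16$, by (B).
Thus subgroups of finite index in $\pi$ have bounded index,
and so $\pi$ is finite.
The universal cover is spin, with $\sigma=-16$ and $\chi=24$,
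and so is homeomorphic to the $K3$ surface \cite{FQ90}.
The intersection form of $M$ is even, since $K$ is characteristic.
Hence $8$ divides $\sigma(M)$, and $|\pi|\leq2$.
If $|\pi|=2$ then $M$ is not spin, by Rokhlin's Theorem.
It has the intersection form, $w_2$-type and Kirby-Siebenmann invariant
of the Enriques surface, and so is homeomorphic to it \cite{HK93}.

Now suppose that $\sigma(M)=0$. Then $\chi(M)=0$,
and every finite cover of $M$ has $\beta_1=b^++1\geq2$.
The group $\pi$ is virtually solvable, by Corollary A,
and so the theorem quoted above applies.
A group with two ends has $\beta_1\leq1$.
If $C<\mathbb{Q}$ and a finitely generated group $C\rtimes{Z}$ has
$\beta_1\geq2$ then $Z$ acts trivially on $C$ and the group is $Z^2$.
This is excluded by Corollary B.
Hence $M$ is aspherical, and $\pi$ is torsion-free and
virtually polycyclic, of Hirsch length 4.

Since $\beta_1(M)\geq2$ there is an epimorphism from $\pi$ to $Z^2$.
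Its kernel is torsion-free and virtually polycyclic, of Hirsch length 2,
and so is the group of the torus or of the Klein bottle.
Thus $M$ is homotopy equivalent to the total space of a bundle over $T^2$
with one of these surfaces as fibre.
The fibre is orientable, since $M$ is.
Homotopy equivalent closed aspherical 4-manifolds with
virtually polycyclic fundamental group are homeomorphic
(\S11.5 of \cite{FQ90}), which gives (3).
For the geometries of these bundles see \cite{Ue90}.
\end{proof}

\section{counting tori in covering spaces}

In this section $X$ is a symplectic 4-manifold which is homotopy equivalent
to $S^2\times{T^2}$, and $\pi=\pi_1(X)\cong{Z^2}$.
Then $H_2(X;\mathbb{Z})$ has a basis $\{F,T\}$,
where $F$ is the image of a generator of $\pi_2(X)$,
$F^2=T^2=0$ and $F\cdot{T}=1$.
The class $F$ is dual to the cup product of a basis for $H^1(X;\mathbb{Z})$.
Since $\omega^2>0$ we may choose signs so that $\omega\cdot{F}$
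and $\omega\cdot{T}$ are both positive.
The class $K$ is divisible by 2 and $K^2=0$,
so $K$ is an even multiple of $F$ or of $T$.
We shall assume throughout this section that
\[K=(2g-2)T,\quad\text{where}\quad{g\geq1}.\]

Let $\mathcal{S}$ be the set of subgroups of finite index in $\pi$.
For $\Lambda\in\mathcal{S}$ let $X_\Lambda$ be the associated covering space,
and let $T_\Lambda$ be the pullback of $T$.
The class $F$ lifts to $X_\Lambda$, and the lift meets $T_\Lambda$ once.
Hence $X_\Lambda$ satisfies the same hypotheses as $X$, {\it with the same $g$}.
Let
\[\zeta_\Lambda(t)=\sum_{m\geq0}SW_{X_\Lambda}(mT_\Lambda)t^m.\]

\begin{lemma}
$\zeta_\Lambda(t)=\Delta_\Lambda(t)/(1-t)^2$,
where $\Delta_\Lambda\in\mathbb{Z}[t]$ has degree $2g$,
constant term $1$ and leading coefficient $\pm1$,
and $\Delta_\Lambda(1)=\pm1$.
\end{lemma}

\begin{proof}
We may assume that $\Lambda=\pi$. By (D),
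\[SW(mT)=\varepsilon(m-g+1)+SW^-(mT),\]
for some $\varepsilon=\pm1$ which is independent of $m$.
By (A) and (D), $SW^-(mT)$ is 0 if $m>2g-2$, and is $\pm1$ if $m=2g-2$.
Thus $N(t)=\sum_{m\geq0}SW^-(mT)t^m$ is a polynomial of degree $2g-2$
with leading coefficient $\pm1$, and
\[(1-t)^2\zeta_\pi(t)=(1-t)^2N(t)+\varepsilon(t-(g-1)(1-t)).\]
The right hand side has value $\varepsilon$ at $t=1$,
and the constant term is $SW(0)=1$.
\end{proof}

Let $\mu$ be the M\"obius function,
and let $\sigma_1(d)$ be the sum of the divisors of $d$,
with $\sigma_1(d)=0$ if $d$ is not an integer.
The group $Z^2$ has $\sigma_1(d)$ subgroups of index $d$.
We define operators on functions $f:\mathcal{S}\to\mathbb{R}$ by
\[(\Theta_df)(\Lambda)=\sum_{[\Lambda:\Lambda']=d}f(\Lambda')
\quad\text{and}\quad
U_n=\sum_{dm=n}m\mu(m)\Theta_d.\]
The Hecke operators $\Theta_d$ commute,
and $\Theta_{dd'}=\Theta_d\Theta_{d'}$ if $(d,d')=1$.
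Hence $U_{nn'}=U_nU_{n'}$ if $(n,n')=1$.
By M\"obius inversion,
\begin{equation}\label{mob}
\sum_{dm=n}m\mu(m)\sigma_1(d/c)=[c|n],
\end{equation}
where $[c|n]$ is 1 if $c$ divides $n$ and 0 otherwise.
In particular, $U_n$ fixes the constant functions.

Write $t\zeta_\Lambda'(t)/\zeta_\Lambda(t)=\sum_{n\geq1}\psi_n(\Lambda)t^n$.
Thus $\psi_1(\Lambda)=SW_{X_\Lambda}(T_\Lambda)$.

\begin{lemma}
$\psi_n=U_n\psi_1$, for all $n\geq1$.
\end{lemma}

\begin{proof}
It is enough to check this at $\Lambda=\pi$.
Fix $n$, and let $J$ be a generic compatible almost complex structure on $X$.
If a simple $J$-curve represents a class $B$ then $B^2\geq{K\cdot{B}}$,
by the dimension formula, and $B^2+K\cdot{B}\geq-2$, by adjunction.
Since the intersection form is even, $B^2\geq0$.
As $\omega\cdot{B}>0$, the class $B$ is a combination of $F$ and $T$
with nonnegative coefficients.
Hence every component of a $J$-holomorphic cycle in a class $mT$
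represents a multiple of $T$.
There are no $J$-spheres in such classes, since the expected dimension is $-2$,
and so the components are embedded tori, by adjunction.

We recall how these are counted in \cite{Ta96}.
There are finitely many such tori $C$ with $[C]=eT$ and $e\leq{n}$.
The normal Cauchy-Riemann operator of $C$ is invertible,
as are its lifts to the unbranched covers of $C$ of degree at most $\max\{n,4\}$.
Twisting the operator by a real line bundle $\lambda$ on $C$
gives a sign $s(\lambda)=\pm1$,
the parity of the spectral flow to a complex linear operator.
Let $s$ be the sign for the trivial bundle,
and let $i$ be the number of nontrivial $\lambda$ with $s(\lambda)=-1$.
Then (E) gives
\[\zeta_\pi(t)\equiv\prod_CP_i(t^e)^s\quad\text{mod }(t^{n+1}),\]
where $e$, $i$ and $s$ depend on $C$, and
\[P_0=\frac1{1-t},\quad{P_1}=1+t,\quad{P_2}=\frac{1+t}{1+t^2},
\quad{P_3}=\frac{(1+t)(1-t^2)}{1+t^2}.\]
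Let $v_0=v_1=0$ and $v_2=v_3=4$. By direct calculation,
\begin{equation}\label{log}
tP_i'/P_i=\sum_{k\geq1}(1-2i[2|k]+v_i[4|k])t^k.
\end{equation}

The lift of the normal operator to a cover of $C$ splits according to the
characters of the covering group.
Pairs of conjugate characters contribute $+1$ to its sign.
Hence the sign of the cover is the product of the $s(\lambda)$,
taken over the $\lambda$ which become trivial on it.
Among the subgroups of index $d$ in $\pi_1(C)$,
there are $\sigma_1(d/2)$ in each of the three subgroups of index 2,
and $\sigma_1(d/4)$ in the intersection of any two of these,
which is the intersection of all three.
Therefore the sum of the signs of the connected covers of degree $d$ is
\begin{equation}\label{sign}
N_d(C)=s(\sigma_1(d)-2i\sigma_1(d/2)+v_i\sigma_1(d/4)).
\end{equation}
We set $N_d(C)=0$ if $d$ is not an integer.
On comparing (\ref{log}) and (\ref{sign}) by means of (\ref{mob}) we obtain
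\begin{equation}\label{IP}
\psi_n(\pi)=\sum_{dm=n}m\mu(m)\sum_CeN_{d/e}(C).
\end{equation}
(This is the calculation of \cite{IP97}.)

It remains to identify the inner sum.
Since $[C]\cdot{F}=e$, the composite $C\to{X}\to{K(\pi,1)}$ has degree $\pm{e}$.
Thus $\pi_1(C)$ maps isomorphically onto a subgroup $\Lambda_C$ of index $e$.
Let $\Lambda$ have index $d\leq{n}$, and lift $J$ to $X_\Lambda$.
Each component of the preimage of $C$ is the cover of $C$ associated to
$\Lambda\cap\Lambda_C$, and represents
$[\Lambda:\Lambda\cap\Lambda_C]T_\Lambda$.
This class is $T_\Lambda$ if and only if $\Lambda\leq\Lambda_C$,
and there are then $e$ components.
Conversely, a holomorphic cycle in the class $T_\Lambda$ projects to one
in the class $dT$, and so is one of these components.
They are embedded and nondegenerate,
so their signed number is $Gr(T_\Lambda)=\psi_1(\Lambda)$.
Summing over all $\Lambda$ of index $d$ gives
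\[(\Theta_d\psi_1)(\pi)=\sum_CeN_{d/e}(C),\]
and the lemma follows from (\ref{IP}).
\end{proof}

\section{a lemma on sublattices}

The next lemma is purely algebraic.
Its model is the fact that a knot whose cyclic branched covers
are all homology spheres has trivial Alexander polynomial.

\begin{lemma}
Let $h\geq0$.
Suppose that for each $\Lambda\in\mathcal{S}$ we are given
a monic polynomial in $\mathbb{Z}[z]$ of degree $h$,
whose values at $0$ and at $1$ are $\pm1$.
Let $p_n(\Lambda)$ be the sum of the $n$th powers of its roots.
If $p_n=U_np_1$ for all $n\geq1$ then $h=0$.
\end{lemma}

\begin{proof}
Let $R(\Lambda)$ be the divisor of roots,
viewed as a finitely supported function from $\mathbb{C}^\times$ to $\mathbb{Z}$.
Let $\mathcal{R}$ be the union of the supports of all the $R(\Lambda)$.
If $\rho\in\mathcal{R}$ then $\rho$ and $1-\rho$ are both algebraic units.

We show first that $\rho$ is a root of unity.
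Suppose that $\rho$ lies in the support of $R(\Lambda)$,
and let $\ell>2h$ be prime. Let
\[G=\sum_{[\Lambda:\Lambda']=\ell}R(\Lambda')-\ell{R(\Lambda)}-R_\ell(\Lambda),\]
where $R_\ell(\Lambda)$ is the divisor of $\ell$th powers of the roots.
If $\ell$ does not divide $m$ then
\[p_{\ell{m}}=U_\ell{U_m}p_1=(\Theta_\ell-\ell)p_m,\]
and so $\sum_zG(z)z^m=0$.
Thus if $\xi^\ell=1$ the function $z\mapsto{G(\xi{z})}-G(z)$ has
vanishing moments of every positive order, and so is 0.
If $\rho^\ell$ were not in $\mathcal{R}$ then $G(\rho^\ell)<0$,
and so $G$ would be negative at each of the $\ell$ points $\xi\rho^\ell$.
But $G$ is negative at no more than $2h$ points.
Hence $\rho^\ell\in\mathcal{R}$, and so $1-\rho^\ell$ is a unit,
for all primes $\ell>2h$.
The equation $u+u'=1$ has only finitely many solutions in units
of the number field $\mathbb{Q}(\rho)$, by Siegel's Theorem.
(See Chapter 5 of \cite{BG06}.)
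Therefore two distinct powers of $\rho$ are equal.

The elements of $\mathcal{R}$ have degree at most $h$,
and so there is an $N\geq1$ such that $\rho^N=1$ for all $\rho\in\mathcal{R}$.
Since $1\notin\mathcal{R}$, we have
\[p_N=h\quad\text{and}\quad{p_1}+\dots+p_N=0,\]
as functions on $\mathcal{S}$. All the $p_n$ are bounded.

The operators $\Theta_d/\sigma_1(d)$ commute,
preserve positivity and fix the constants.
Their adjoints act on the compact convex set of means on $\ell^\infty(\mathcal{S})$,
and have a common fixed point $\mathfrak{m}$, by the Markov-Kakutani Theorem.
Then $\mathfrak{m}(U_nf)=\mathfrak{m}(f)$ for all bounded $f$, by (\ref{mob}).
Hence $\mathfrak{m}(p_n)=\mathfrak{m}(p_1)$ for all $n$, and so
\[Nh=N\mathfrak{m}(p_N)=\mathfrak{m}(p_1+\dots+p_N)=0.\qedhere\]
\end{proof}

\section{symplectic manifolds with $\pi_2\cong{Z}$}

We may now return to the manifolds considered in \cite{Hi10}.

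\begin{theorem}
Let $M$ be a closed symplectic $4$-manifold with $\pi_2(M)\cong{Z}$
and $\pi_1(M)\not=1$,
and let $F\in{H_2(M;\mathbb{Z})}$ be the image of a generator of $\pi_2(M)$.
Then either
\begin{enumerate}
\item$M$ is diffeomorphic to the total space of an $S^2$-bundle over
an aspherical orientable surface, and has geometry
$\mathbb{S}^2\times\mathbb{E}^2$ or $\mathbb{S}^2\times\mathbb{H}^2$; or

\item$\chi(M)=0$, $K\cdot\omega>0$ and $K$ is a nonzero multiple of $F$
in rational homology.
\end{enumerate}
In particular, $(1)$ holds whenever $K\cdot{F}\not=0$.
\end{theorem}

\begin{proof}
Some finite cover $X$ of $M$ is homotopy equivalent to the product of $S^2$
with an aspherical orientable surface \cite{Hi10}.
Hence $\sigma(M)=0$, $\chi(M)\leq0$ and $F^2=0$.
In particular, $M$ is minimal and $K^2=2\chi(M)$.
If $\chi(M)<0$ or $K\cdot\omega<0$ then $M$ is diffeomorphic to
an $S^2$-bundle space, by (C).
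Such spaces are geometric, by Theorems 10.8 and 10.9 of \cite{Hi02}.

We may therefore assume that $X\simeq{S^2}\times{T^2}$
and $K\cdot\omega\geq0$.
In the notation of \S5, the canonical class of $X$ is then either
a positive multiple of $F$ or $(2g-2)T$, for some $g\geq1$.
In the first case we obtain (2), on projecting to $M$.

In the second case write $\Delta_\Lambda(t)=\Pi_{k=1}^{2g}(1-\rho_kt)$.
By Lemma 5, the $\rho_k$ are the roots of a monic integral polynomial
of degree $2g$ whose values at 0 and 1 are $\pm1$.
Their power sums satisfy $\psi_n=2-p_n$.
Since $U_n$ fixes the constants, $p_n=U_np_1$ for all $n$, by Lemma 6.
Hence $2g=0$, by Lemma 7, which is a contradiction.
\end{proof}

The case $g=1$ of this argument gives a second proof of Corollary B,
which does not use Theorem 2.
The argument does not reach case (2),
because a torus representing a multiple of $F$
carries a subgroup of infinite index in $\pi_1(M)$.
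Does this case occur?

Theorem 4 uses linearity only to control the group by means of
the {\it mod}-(2) homology of its subgroups of finite index.
Is $\beta_1(M;\mathbb{F}_p)\leq4$ also for odd primes $p$, when $K=0$?

\end{document}
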